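\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Lh}{\mathscr{L}_h}
\newcommand{\U}{\mathcal{U}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

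\begin{document}
\title{Hearing the metric and the magnetic field of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the inverse spectral problem for the semiclassical magnetic Laplacian on surfaces with a generic positive field. For every smooth closed surface $(M,g)$ and a residual set of smooth positive fields $B$, the eigenvalues of size $O(h)$, known modulo $O(h^\infty)$, determine $(M,g,B)$ up to isometry among all closed surfaces with a positive field. No symmetry, analyticity or curvature condition is required. We also prove that a generic analytic magnetic well on the plane is determined, together with the metric, by the same data.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The magnetic Laplacian of a surface}
A \emph{magnetic surface} is a triple $(M,g,B)$, where $(M,g)$ is a smooth, complete, connected, oriented Riemannian surface without boundary and $B$ is a smooth positive function.

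If $M$ is not compact, we choose a $1$-form $A$ with $\dd A=B\,\dd V_g$ and let $\Lh=(-ih\dd-A)^*(-ih\dd-A)$. If $M$ is closed, $A$ exists only locally. We then restrict $h$ to the values for which $(2\pi h)^{-1}\int_MB\,\dd V_g$ is an integer, and let $\Lh=h^2\nabla^*\nabla$, where $\nabla$ is any Hermitian connection with curvature $-ih^{-1}B\,\dd V_g$ on a line bundle. In an isothermal chart, where $g=e^{2\eta}|\dd x|^2$, the operator acts on half-densities by
\begin{equation}\label{eq.iso}
\Lh=e^{-\eta}(\pi_1^2+\pi_2^2)e^{-\eta},\qquad \pi_j=-ih\partial_j-A_j,\qquad \partial_1A_2-\partial_2A_1=e^{2\eta}B.
\end{equation}
When $M$ is closed, or when $B\to+\infty$ at infinity, the spectrum is a sequence of eigenvalues $\lambda_0(h)\le\lambda_1(h)\le\dots$, repeated according to multiplicity.

\begin{definition}
Two such magnetic surfaces are \emph{isospectral} if, along some sequence $h\to0$ and for every $C>0$,
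\[\lambda_\ell(h)-\tilde\lambda_\ell(h)=O(h^\infty)\quad\text{uniformly for }\min(\lambda_\ell(h),\tilde\lambda_\ell(h))\le Ch.\]
They are \emph{isometric} if there is a Riemannian isometry $F:\tilde M\to M$ with $\tilde B=B\circ F$.
\end{definition}

\subsection{Context and motivation}
The direct spectral problem is well understood. If $B$ has a unique non-degenerate minimum $b_0$, with Hessian $2H$, then by Helffer and Kordyukov \cite{HK}
\[\lambda_\ell(h)=b_0h+\Big(2\ell\frac{\sqrt{\det H}}{b_0}+\frac{(\Tr H^{1/2})^2}{2b_0}\Big)h^2+o(h^2).\]
Guedes Bonthonneau, Nguyen Duc, Raymond and V\~u Ng\d oc \cite{GNRV} compute this expansion to all orders, on an arbitrary surface, by a WKB construction. The higher Landau levels, near $3hB,5hB,\dots$, are described by normal forms \cite{RVN,Mor} and by trace expansions \cite{Cha,Kor}. All these results express the spectrum through the geometry of $(M,g,B)$. It is natural to ask how much of this geometry the spectrum retains, a question which goes back at least to Montgomery \cite{Mon}.

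The known answers rely on special structure. Guillemin and Wang \cite{GW} recover radially symmetric fields on the Euclidean plane; see also \cite{FHS} for recent results in low dimension. If the metric is known, and has an Anosov geodesic flow and a simple length spectrum, the wave trace determines the magnetic potential up to gauge \cite{CL,DF}. For electric wells in dimension at least two, the theorems of \cite{GU,Hez,Wei} recover analytic potentials which have a symmetry. In the other direction, there are isospectral magnetic systems which are not classically equivalent \cite{GKSW}.

The purpose of this article is to show that generically the spectrum retains everything: the surface, its metric and the field. To our knowledge, no earlier result recovers a general smooth field and an unknown metric together.

\section{Statements}
\subsection{Closed surfaces}
\begin{definition}
A point of $M$ is \emph{free} if, in some isothermal chart centred there with $\eta(0)=0$, the Taylor coefficients of $B$ are algebraically independent over the field generated by the Taylor coefficients of $\eta$.
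\end{definition}

\begin{assumption}\label{ass.gen}
The surface $M$ is closed, and
\begin{enumerate}[\rm (i)]
\item the free points are dense in $M$;
\item the map $\Sigma=(B,\Delta_gB,\dots,\Delta_g^4B):M\to\RR^5$ is an embedding.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{th.closed}
Let $(M,g,B)$ satisfy Assumption~\ref{ass.gen}. Every closed magnetic surface which is isospectral to $(M,g,B)$ is isometric to it.
\end{theorem}

Nothing is assumed about the second surface, not even its genus. Assumption~\ref{ass.gen} is generic in $B$ for each fixed metric (Appendix~\ref{app.gen}), which gives the following.

\begin{corollary}\label{cor.closed}
Let $(M,g)$ be any smooth closed connected oriented surface. For $B$ in a residual subset of $\mathscr C^\infty(M,(0,\infty))$, the spectrum determines $(M,g,B)$ up to isometry among all closed magnetic surfaces. The same holds for a residual set of fields with a prescribed flux.
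\end{corollary}

\begin{remark}
Some condition on $B$ is necessary: all flat tori of a given area, with $B=1$, have the same magnetic spectrum for every $h$. The orientation cannot be recovered, since reversing it replaces $\Lh$ by its complex conjugate. We make no claim about the holonomy of $\nabla$ or about surfaces with boundary.
\end{remark}

\subsection{Magnetic wells on the plane}
\begin{assumption}\label{ass.well}
The surface $M$ is diffeomorphic to $\RR^2$, and $g$ and $B$ are real-analytic. The field $B$ tends to $+\infty$ at infinity, has finitely many critical values, and has a unique global minimum, which is non-degenerate.
\end{assumption}

\begin{theorem}\label{th.well}
Consider two isospectral magnetic surfaces satisfying Assumption~\ref{ass.well}. If the free points of one of them are dense, the two surfaces are isometric.
\end{theorem}

Let $\mathscr H$ be the Banach space of real functions on $\RR^2$ which have a bounded holomorphic extension to $\{|\Im x|<1\}$.

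\begin{corollary}\label{cor.well}
Let $B_0$ satisfy Assumption~\ref{ass.well} on the Euclidean plane, with $|\nabla B_0|\ge1$ outside a compact set. For $u$ in a residual subset of a neighbourhood of $0$ in $\mathscr H$, the well $B_0+u$ is determined up to isometry by its spectrum, among all magnetic surfaces satisfying Assumption~\ref{ass.well}.
\end{corollary}

\subsection{Organization of the article}
Section~\ref{sec.closed} contains the proof of Theorem~\ref{th.closed}. We first separate the contributions of the overlapping Landau levels $\nu hB$, $\nu=1,3,5,\dots$. This reveals a second function $W$ on $M$ and a sequence of spectral invariants $J_j$, which are distributions on the image of $(B,W):M\to\RR^2$. Each $J_j$ is a sum over the sheets of this map. We then separate the sheets by differentiating the identities $J_j=\tilde J_j$ with a derivation of the field $\RR$. The idea of using algebraic independence to pass from a nonlinear identity to a linearized one is borrowed from Connelly's work on rigid frameworks \cite{Con}. The linearized operators have explicit principal symbols, from which the metric can be read.

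Theorem~\ref{th.well} is proved in Section~\ref{sec.well}. Appendix~\ref{app.zeta} establishes the property of the Riemann zeta function which separates the Landau levels, and Appendix~\ref{app.gen} proves the two corollaries.

\section{Proof of Theorem~\ref{th.closed}}\label{sec.closed}
\subsection{A normal form}
Near a point of $M$, choose coordinates $y$ with $B\,\dd V_g=\dd y_1\wedge\dd y_2$, and the gauge $A=\frac12(y_1\dd y_2-y_2\dd y_1)$. On half-densities,
\begin{equation}\label{eq.model}
\Lh=\sum\pi_i\Gamma^{ij}(y)\pi_j+h^2V(y),\qquad\det\Gamma=B^2 .
\end{equation}
We keep $\Gamma$ and $V$ on a neighbourhood $\Omega$ of the point and extend them to $\RR^2$, with $\Gamma>0$, and with $\Gamma=\mathrm{Id}$ and $V=0$ outside a compact set. Let
\[r=(-\pi_2,\pi_1),\qquad X=y-r,\qquad I=r_1^2+r_2^2 .\]
Then $[r_1,r_2]=-[X_1,X_2]=ih$, and $X$ commutes with $r$. The eigenvalues of $I$ are the numbers $\nu h$, with $\nu$ odd and positive. We use $(X,r)$ as coordinates on phase space, and we identify $(X,0)$ with the point $y=X$.

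\begin{notation}
The Moyal product is denoted by $\#$, and $a\circ c=\frac12(a\#c+c\#a)$. A formal series in $(r,h)$, with coefficients depending on $X$, is \emph{even} if it is real and contains only even powers of $h$. Its average over the rotations of $r$ is $\av a$. We always write the average of an even series as a series in $h^2$ and in the Moyal powers of $I$. This is possible because
\begin{equation}\label{eq.rec}
|r|^{2k+2}=I\#|r|^{2k}+h^2k^2|r|^{2k-2}.
\end{equation}
\end{notation}

The next lemma is the normal form of \cite{RVN,Mor}, in the version that we need.

\begin{lemma}\label{lem.nf}
The operator \eqref{eq.model} satisfies $U_h\Lh U_h^*=N_h+R_h$, where:
\begin{enumerate}[\rm (i)]
\item $U_h$ is a product of two operators $\exp(iS^w/h)$. Each $S$ is a real compactly supported symbol with an expansion in $h^2$, and its principal part is $O(|r|^2)$.
\item $N_h$ commutes with $I$, satisfies $N_h\ge cI-Ch^2$ with $c>0$, and has the expansion
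\[N=\sum_{j+k\ge1}N_{jk}(X)\,I^jh^{2k},\qquad N_{10}=B .\]
\item The symbol of $R_h$ and its derivatives are $O\big((|r|^2+h)^k(1+|X|)^{-3}\big)$ for all $k\ge3$.
\end{enumerate}
The Taylor series of the $N_{jk}$ at a point depend only on those of $\Gamma$ and $V$. If $\Gamma$ and $V$ are analytic on $\Omega$, so are the $N_{jk}$.
\end{lemma}

\begin{proof}
Give $r$ the degree $1$ and $h$ the degree $2$. The lowest term of the symbol is the quadratic form $\Gamma(X)(\pi,\pi)$. The matrix $(\Gamma/B)^{-1/2}$ is the exponential of a symmetric traceless matrix. Hence there is a Hamiltonian $S_2(X,r)$, quadratic in $r$, whose time-one flow turns this term into $B(X)|r|^2$. By Egorov's theorem, the conjugated symbol is an even series $B|r|^2+(\text{degree}\ge3)$.

If $S_k$ has degree $k\ge3$, then $\frac ih[S_k,B|r|^2]$ is, modulo higher degrees, $\pm2B$ times the angular derivative of $S_k$. Since $B>0$, we can successively remove all terms with zero average by an even series $S_3+S_4+\cdots$. The coefficients are supported in a fixed compact set. We cut off $S_2$ in $r$, and sum $S_3+S_4+\cdots$ by Borel's lemma. We sum $N-I$ in the same way, with cutoffs that are functions of the operator $I$ with small support. This gives (i) and (ii).

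The remainder is flat on $\{r=0,h=0\}$. Modulo Schwartz symbols it is $O(1+|r|^2)$ and supported where $|X+r|\le C$, which gives (iii). Finally, each $N_{jk}$ is obtained by differentiations, divisions by $B$ and linear differential equations in time, in which $X$ is a parameter. This proves the last two assertions.
\end{proof}

We write $\U$ for the action of $a\mapsto U_haU_h^*$ on formal series. It preserves even series, and it is local in $X$ because the flows in (i) fix every point of $\{r=0\}$.

We shall use the following description of Moyal exponentials:
\begin{equation}\label{eq.exp}
\exp_\#(\sigma a)=e^{\sigma a}\Big(1+\sum_{l\ge1}h^{2l}p_l\Big),
\end{equation}
where $p_l$ is a polynomial of degree at most $3l$ in the derivatives of $\sigma a$. To see this, solve $\partial_\sigma\exp_\#(\sigma a)=a\circ\exp_\#(\sigma a)$ order by order. The term in $h^{2l}$ of the product $\circ$ differentiates the exponential $2l$ times, so it raises the degree by at most $2l+1\le3l$.

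\subsection{Spectral invariants}
\subsubsection{Definition}
Set $W=N_{01}$ and $\Theta=(B,W)$. We introduce formal variables $\eps,t,s$ and substitute
\begin{equation}\label{eq.subs}
I=\eps t,\qquad h^2=\eps s .
\end{equation}
Then $\Phi:=N/\eps=\varphi+O(\eps)$, where $\varphi=tB+sW$. Let $E=\exp_\#(-\Phi)$, the Moyal product being taken in $X$. By \eqref{eq.exp}, for $\chi\in\mathscr C_0^\infty(\Omega)$,
\[\av{\U\chi}\,E=e^{-\varphi}\sum_{j\ge0}\eps^j\sum_{\alpha,\beta}e_{j\alpha\beta}(X)\,t^\alpha s^\beta .\]
The inner sums are finite. The functions $e_{j\alpha\beta}$ are linear in $\chi$ and supported in $\supp\chi$. On the plane with coordinates $(b,w)$, we define the compactly supported distributions
\[J_j[\chi]=\sum_{\alpha,\beta}\partial_b^\alpha\partial_w^\beta\,\Theta_*(e_{j\alpha\beta}\,\dd X).\]
In particular $J_0[\chi]=\Theta_*(\chi B\,\dd V_g)$. The Laplace transforms $Z_j(t,s)$ of the $J_j[\chi]$ satisfy
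\begin{equation}\label{eq.Z}
\sum_j\eps^jZ_j(t,s)=\int\av{\U\chi}\,E\,\dd X .
\end{equation}
For $0\le k\le n$, we also define distributions with compact support in $(0,\infty)$ by
\begin{equation}\label{eq.u}
u_{nk}[\chi]=\partial_b^{2k}\int\frac{(-w)^k}{k!}\,J_{n-k}[\chi]\,\dd w .
\end{equation}
The Laplace transform of $u_{nk}[\chi]$ is $t^{2k}\partial_s^kZ_{n-k}(t,0)/k!$.

\subsubsection{The trace formula}
Trace expansions of the following kind are known \cite{Cha,Kor}. We need their exact dependence on $\nu$.

\begin{proposition}\label{prop.trace}
For $\chi\in\mathscr C_0^\infty(\Omega)$ and $\psi\in\mathscr C_0^\infty(\RR)$,
\[\Tr\big(\chi\,\psi(\Lh/h)\big)\sim\frac1{2\pi h}\sum_{n\ge0}h^n\,T_n(\psi),\]
where $T_n$ is a distribution whose $n$-th derivative is given by
\begin{equation}\label{eq.T}
T_n^{(n)}(\psi)=\sum_{\nu\ \mathrm{odd}}\ \sum_{k=0}^n\nu^{-2k}\,u_{nk}[\chi]\big(\psi(\nu\,\cdot)\big).
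\end{equation}
\end{proposition}

\begin{proof}
\emph{Reduction to \eqref{eq.model}.} Write $\psi(\Lh/h)$ as the integral of $\cos(\sigma\sqrt{\Lh/h})$ against a Schwartz function of $\sigma$. By finite speed of propagation, the part $|\sigma|\le\delta h^{-1/2}$ of the trace depends only on the operator within distance $\delta$ of $\supp\chi$. The other part is a function of $\Lh$ bounded by $O(h^\infty)(1+\Lh/h)^{-2}$. By local elliptic regularity, $\chi(1+\Lh/h)^{-1}$ has Hilbert--Schmidt norm $O(h^{-C})$ for every cutoff $\chi$. So this part contributes $O(h^\infty)$, and we may work with \eqref{eq.model} on $\RR^2$.

\emph{Removal of $R_h$.} Let $P=U_h\Lh U_h^*/h$ and $P'=N_h/h$. By Lemma~\ref{lem.nf}(iii), for every $k$ there is $k'$ such that $R_h(1+I/h)^{-k'}$ has trace norm $O(h^k)$. The same holds for $U_h^*R_hU_h$, whose symbol satisfies the same estimates.

Let $\psi_1\in\mathscr C_0^\infty(\RR)$. The operator $(1+I/h)^{k'}\psi_1(P')$ is uniformly bounded by Lemma~\ref{lem.nf}(ii). So is $(1+I/h)^{k'}\psi_1(\Lh/h)$, by the elliptic estimates $\|\pi^\alpha u\|\le C_\alpha\|(\Lh+h)^{|\alpha|/2}u\|$. Thus $R_h\psi_1(P)$ and $R_h\psi_1(P')$ are $O(h^\infty)$ in trace norm. If $\psi\psi_1=\psi$, then
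\[\psi(P)-\psi(P')=\psi(P)\big(\psi_1(P)-\psi_1(P')\big)+\big(\psi(P)-\psi(P')\big)\psi_1(P'),\]
and Duhamel's formula shows that both terms are $O(h^\infty)$ in trace norm.

\emph{Computation of the trace.} We are left with $\Tr(U_h\chi U_h^*\psi(P'))$, which is a finite sum over the eigenspaces $\{I=\nu h\}$. On such an eigenspace, $P'$ is a pseudodifferential operator in $X$ with symbol $N_\nu=h^{-1}N|_{I=\nu h}=\nu B+O(h)$. The compression of $U_h\chi U_h^*$ has symbol $\av{\U\chi}|_{I=\nu h}$.

By the functional calculus \cite[Chapters 8 and 9]{DS}, this eigenspace contributes $(2\pi h)^{-1}\sum h^nT_{n,\nu}(\psi)$. Each $T_{n,\nu}(\psi)$ is a finite sum of integrals $\int c_l(X)\psi^{(l)}(\nu B)\,\dd X$, and the $c_l$ are those of the formal calculus. We can therefore identify the compactly supported distribution $T_{n,\nu}$ by taking $\psi(v)=e^{-\theta v}$, which gives
\[\sum_nh^nT_{n,\nu}(e^{-\theta\,\cdot})=\int\av{\U\chi}\exp_\#(-\theta N_\nu)\,\dd X=\sum_j\Big(\frac h\theta\Big)^jZ_j(\theta\nu,\theta h).\]
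Here we used \eqref{eq.Z} with $\eps=h/\theta$, $t=\theta\nu$ and $s=\theta h$. Extracting the coefficient of $h^n$ and multiplying by $\theta^n$ yields \eqref{eq.T}.
\end{proof}

\subsubsection{Separation of the Landau levels}
\begin{proposition}\label{prop.inv}
The function $W$ and the distributions $J_j[\chi]$ are independent of the chart and of the normal form. Hence $\Theta$ is defined on all of $M$. If $B$ is proper, summing over a partition of unity defines distributions $J_j=J_j[1]$. Two isospectral closed magnetic surfaces have the same $J_j$ for all $j$.
\end{proposition}

\begin{proof}
Suppose that the right-hand side of \eqref{eq.T} vanishes for some distributions $u_{nk}$ with compact support in $(0,\infty)$. By truncation, we may take $\psi(v)=v^{-z}$ with $\Re z>1$. We find
\[\sum_{k=0}^n\zeta(z+2k)\,(1-2^{-z-2k})\,u_{nk}(v^{-z})=0 .\]
The Mellin transforms $u_{nk}(v^{-z})$ are entire functions of exponential type. By Lemma~\ref{lem.zeta}, they all vanish. So the $T_n$ determine the $u_{nk}$, hence all derivatives $\partial_s^kZ_j(t,0)$, hence the $J_j[\chi]$.

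The traces do not depend on the normal form, so neither do the $J_j[\chi]$. Since $J_0[\chi]=\Theta_*(\chi B\,\dd V_g)$ for all $\chi$, neither does $W$. On a closed surface, Proposition~\ref{prop.trace} shows that there are $O(h^{-1})$ eigenvalues below $Ch$. Isospectral surfaces therefore have the same traces $\Tr\psi(\Lh/h)$ modulo $O(h^\infty)$ along a sequence, and so the same $J_j$.
\end{proof}

\subsubsection{The contribution of one sheet}
We call $x\in M$ \emph{regular} if $\dd B\wedge\dd W\ne0$ at $x$. Then $(b,w)=\Theta$ are local coordinates near $x$. Let $(b_0,w_0)=\Theta(x)$. If $\chi$ has small support and equals $1$ near $x$, then $J_j[\chi]$ is smooth. We denote its Taylor series at $(b_0,w_0)$ by $\J_{j,x}$. If $B$ is proper and $(b_0,w_0)$ is a regular value, then $J_j$ is smooth near that value, and its Taylor series is
\begin{equation}\label{eq.sheets}
\sum_{x\in\Theta^{-1}(b_0,w_0)}\J_{j,x}.
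\end{equation}

The \emph{type} of a regular point is the Taylor series of $g$ in the coordinates $(b,w)$. Two points of the same type, on any two surfaces, have the same $\J_{j,x}$. Indeed, reversing an orientation does not change the traces. We may thus choose charts in which the operators \eqref{eq.model} have the same Taylor series, and apply Lemma~\ref{lem.nf}.

To compute $\J_{j,x}$, centre the chart $y$ at $x$ and write $\dd X=\rho\,\dd b\,\dd w$ with $\rho>0$. For a formal power series $a(X)$, regarded as a series in $(b-b_0,w-w_0)$, let
\[\I\big(a\,t^\alpha s^\beta e^{-\varphi}\big)=\partial_b^\alpha\partial_w^\beta(a\rho).\]
Then $\sum\eps^j\J_{j,x}=\I(E)$. The map $\I$ annihilates \emph{divergences}, that is, sums of terms $\partial_{X_i}(ae^{-\varphi})$. Indeed, for a smooth representative of $a$ with small support, the corresponding distribution has Laplace transform $\int\partial_{X_i}(ae^{-\varphi})\,\dd X=0$.

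\subsection{Variation of the invariants}
In this subsection a point of $M$ is fixed, and all functions are replaced by their Taylor series at this point.

\subsubsection{Derivations}
Choose an oriented isothermal chart $x=(x_1,x_2)$ centred at the point, with $\eta(0)=0$. Take $A_1=0$ and $A_2=\int_0^{x_1}e^{2\eta}B\,\dd x_1$. Let $\mathcal H$ be the symbol of \eqref{eq.iso}.

The changes of chart and of gauge, followed by the conjugation of Lemma~\ref{lem.nf}, define an isomorphism of formal Weyl algebras, still denoted by $\U$. It satisfies $\U\mathcal H=N$. It preserves even series and the filtration by total degree, in which $h$ has degree $2$.

A \emph{derivation} is an additive map $D:\RR\to\RR$ which satisfies Leibniz' rule. It obeys the chain rule for rational functions with rational coefficients. If some real numbers are algebraically independent over a subfield, there is a derivation which vanishes on the subfield and takes any prescribed values on these numbers. We set $Di=0$ and let $D$ act on series coefficient by coefficient. It is then a derivation for $\#$. Put
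\[f_1=D\eta,\qquad f_2=e^{-2\eta}DA_2 .\]

\begin{lemma}\label{lem.DN}
There is an even series $S$, without constant or linear terms, such that
\begin{equation}\label{eq.DN}
DN=-2\av{\U f_1}\circ N-2\av{\U(f_2\circ\pi_2)}+\tfrac ih[\av S,N].
\end{equation}
\end{lemma}

\begin{proof}
Since $\eta(0)=0$, we have $De^{-\eta}=-f_1e^{-\eta}$. Then \eqref{eq.iso} gives $D\mathcal H=-2f_1\circ\mathcal H-2f_2\circ\pi_2$.

The map $(D\U-\U D)\U^{-1}$ is a $\mathbb C[[h]]$-linear derivation of the formal Weyl algebra. It preserves the filtration and even series. Its values on the generators satisfy the closedness condition imposed by the commutation relations. By the formal Poincar\'e lemma, it equals $\frac ih[S,\cdot]$ with $S$ as stated. Thus $DN=\U D\mathcal H+\frac ih[S,N]$. It remains to average, noting that $N$ and $DN$ are invariant under rotations of $r$.
\end{proof}

\subsubsection{Principal symbols}
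We represent a differential operator acting on functions of $x$ by its symbol, with $\partial_{x_i}$ replaced by $\xi_i$. We give the variables the following \emph{weights}, which are compatible with \eqref{eq.subs}:
\[X:0,\qquad \xi,\,t,\,s:1,\qquad r:-1,\qquad h:-2,\qquad I:-4,\qquad\eps:-5 .\]
Let
\[\kappa=\frac{|\xi|_g^2}{B},\qquad G(\kappa)=\sum_{j\ge0}\frac1{j!^2}\Big(\frac{h^2\kappa^2}{64}\Big)^j .\]

\begin{lemma}\label{lem.symb}
The maps $f\mapsto\av{\U f}$ and $f\mapsto\av{\U(f\circ\pi_2)}$ are series in $I$ and $h^2$ whose coefficients are differential operators. Their symbols are, respectively,
\[G(\kappa)+(\text{weight}\le-1)\qquad\text{and}\qquad\pm2\xi_1G'(\kappa)+(\text{weight}\le-2).\]
\end{lemma}

\begin{proof}
Since $\U x$ is even, we have $\U x=x^0(X)+\Lambda(X)r+(\text{weight}\le-2)$. Here $x^0$ is the change of chart. Functions of $x$ multiply pointwise under $\#$, so $\U e^{\xi\cdot x}=\exp_\#(\xi\cdot\U x)$. It follows that
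\[\U f=\sum_\alpha c_\alpha\,(\partial^\alpha f)(x^0),\qquad\text{where}\quad\sum_\alpha c_\alpha\xi^\alpha=e^{-\xi\cdot x^0}\exp_\#(\xi\cdot\U x).\]
In \eqref{eq.exp}, the term $h^{2l}p_l$ has weight at most $-4l+3l$. The symbol of $f\mapsto\U f$ is therefore $e^{\omega\cdot r}+(\text{weight}\le-1)$, with $\omega=\Lambda^{\mathsf T}\xi$.

The symbol $\pi_2$ vanishes on the characteristic set, which corresponds to $\{r=0\}$. Hence $\U\pi_2=\ell(X)\cdot r+(\text{weight}\le-2)$. In $\U f\circ\U\pi_2$, the correction of order $h^{2l}$ carries $2l$ derivatives of $\U f$, and each of them raises the weight by at most one. This correction has weight at most $-2l$. The symbol of $f\mapsto\U(f\circ\pi_2)$ is thus $(\ell\cdot r)e^{\omega\cdot r}+(\text{weight}\le-2)$.

We now average. We have $\av{e^{\omega\cdot r}}=\sum_k|\omega|^{2k}|r|^{2k}/(4^kk!^2)$. By \eqref{eq.rec}, $|r|^{2k}$ is a homogeneous polynomial of degree $k$ in $(I,h)$. It has weight at most $-2k$, and its part of weight $-2k$ is its value at $I=0$. This value is $0$ if $k$ is odd, and $h^{2j}\big((2j)!/(2^jj!)\big)^2$ if $k=2j$. So the top-weight part of $\av{e^{\omega\cdot r}}$ is $G(|\omega|^2)$. Applying $\ell\cdot\partial_\omega$, we see that the top-weight part of $\av{(\ell\cdot r)e^{\omega\cdot r}}$ is $2(\ell\cdot\omega)G'(|\omega|^2)$.

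It remains to identify $|\omega|^2$ and $\ell\cdot\omega$. The principal symbol $\mathcal H_0$ equals $B|r|^2+O(|r|^4)$ in the new variables. On $\{r=0\}$, any two functions $a,c$ therefore satisfy
\[\{a,\{c,\mathcal H_0\}\}=2B\,\nabla_ra\cdot\nabla_rc .\]
We compute the left side in the original variables, with $c=\xi\cdot x$. For $a=c$ it equals $2|\xi|_g^2$, and for $a=\pi_2$ it equals $\pm2B\xi_1$. Hence $|\omega|^2=\kappa$ and $\ell\cdot\omega=\pm\xi_1$.
\end{proof}

\begin{lemma}\label{lem.reg}
Every free point is regular.
\end{lemma}

\begin{proof}
Use the chart in the definition of a free point, reflected if necessary. The first derivatives of $B$ are transcendental, so $\dd B\neq0$. Choose $D$ such that $D\eta=0$ and such that, in the variables $x$, the series $DB$ is $x_1^3/6$ or $x_1^2x_2/2$. Then $f_1=0$ and $f_2=O(|x|^4)$. Moreover $\partial_1\Delta f_2$ is $x_1$ or $x_2$, modulo $O(|x|^2)$.

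Take the coefficients of $I$ and of $h^2$ in \eqref{eq.DN}. By Lemma~\ref{lem.symb}, the operator acting on $f_2$ has order at most $2$ in the first one. In the second, it has order $3$ and principal symbol $\pm\xi_1\kappa/8$. Thus, modulo $O(|X|^2)$,
\[DN_{10}=\{S_0,N_{10}\},\qquad DN_{01}=\{S_0,N_{01}\}+c\,(\partial_1\Delta f_2)(x^0),\]
where $c\ne0$ and $S_0=O(|X|^2)$. By the Jacobi identity,
\[D\big(\{N_{10},N_{01}\}(0)\big)=c\,\{N_{10},(\partial_1\Delta f_2)(x^0)\}(0).\]
The right side is non-zero for one of our two choices of $D$. Since $D0=0$, it follows that $\{B,W\}\ne0$ at the point.
\end{proof}

\begin{proposition}\label{prop.lin}
At a regular point there are differential operators $P_j,Q_j$ in $(b,w)$, with formal power series as coefficients, such that
\[D\J_{j,x}=P_jf_1+Q_jf_2\]
for every derivation $D$ with $Db_0=Dw_0=0$. They have orders $5j+1$ and $5j+4$. With $(t,s)$ standing for $(\partial_b,\partial_w)$, their principal symbols are
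\begin{equation}\label{eq.symbols}
p\,\frac{(j+1)\mu^j}{j!\,(j+1)!}\quad\text{and}\quad q\,\frac{\mu^j}{j!\,(j+1)!},\qquad\text{where}\quad\mu=\frac{s\,|t\,\dd b+s\,\dd w|_g^4}{64\,b^2}.
\end{equation}
Here $p$ and $q$ are non-zero and independent of $j$.
\end{proposition}

\begin{proof}
Define $D(ae^{-\sigma\varphi})=(Da-\sigma aD\varphi)e^{-\sigma\varphi}$, where $D\varphi=tDN_{10}+sDN_{01}$ and $\sigma$ is an indeterminate. We claim that $D$ commutes with $\I$. For a smooth one-parameter family with $\Theta(0)$ fixed, the derivative of $\Theta_*(a\,\dd X)$ is
\[\Theta_*(\dot a\,\dd X)-\partial_b\Theta_*(a\dot B\,\dd X)-\partial_w\Theta_*(a\dot W\,\dd X).\]
Each Taylor coefficient of $\Theta_*(a\,\dd X)$ is a rational function, over $\mathbb Q$, of finitely many coefficients of $a$ and $\Theta$. The chain rule gives the same formula for $D$, which is the claim.

Let $E(\sigma)=\exp_\#(-\sigma\Phi)$. At each order in $\eps$, it is $e^{-\sigma\varphi}$ times a polynomial in $\sigma$. Integrating the derivative of $E(1-\sigma)\#DE(\sigma)$, we get
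\[DE=-\int_0^1E(1-\sigma)\#D\Phi\#E(\sigma)\,\dd\sigma .\]
The differences $a\#c-ac$ and the brackets $\frac ih[a,c]$ are divergences. So $DE=-D\Phi\cdot E$ modulo divergences. We insert \eqref{eq.DN}. Its last term contributes a divergence, because $[\av S,\Phi]\#E=[\av S\#E,\Phi]$. Hence
\begin{equation}\label{eq.DJ}
\sum_j\eps^jD\J_{j,x}=2\,\I\big(\av{\U f_1}\,(\Phi\#E)\big)+2\eps^{-1}\,\I\big(\av{\U(f_2\circ\pi_2)}\,E\big).
\end{equation}
This defines $P_j$ and $Q_j$, independently of $D$.

The term of order $\eps^{m-1}$ in $\Phi$ is homogeneous of degree $m$ in $(t,s)$, so $\Phi=\varphi+(\text{weight}\le-3)$. By \eqref{eq.exp}, $E(\sigma)=e^{-\sigma\varphi}(1+(\text{weight}\le-1))$. Consequently
\[\Phi\#E=-E'(1)=e^{-\varphi}\big(\varphi+(\text{weight}\le0)\big).\]
Under $\I$, a monomial $a\,t^\alpha s^\beta\xi^\gamma$ gives a differential operator of order $\alpha+\beta+|\gamma|$. Its principal symbol is $\rho a\,t^\alpha s^\beta\xi^\gamma$, evaluated at $\xi=t\,\dd b+s\,\dd w$.

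By Lemma~\ref{lem.symb}, the two terms of \eqref{eq.DJ} have weights $1$ and $4$, and their top-weight parts are $2\rho\varphi G(\kappa)$ and $\pm4\rho\,\xi_1\eps^{-1}G'(\kappa)$. Since $h^2\kappa^2/64=\eps\mu$, we have
\[G(\kappa)=\sum_j\frac{\eps^j\mu^j}{j!^2},\qquad\eps^{-1}G'(\kappa)=\frac{s\kappa}{32}\sum_j\frac{\eps^j\mu^j}{j!\,(j+1)!}.\]
This gives \eqref{eq.symbols}, with $p=2\rho\,(tb+sw)$ and $q=\pm\rho\,\xi_1s\kappa/8$.
\end{proof}

\subsection{Separation of the sheets}
\begin{proposition}\label{prop.indep}
Let $z_0,\dots,z_m$ be regular points of magnetic surfaces, with the same image $(b_0,w_0)$ and with pairwise distinct types. Suppose that $z_0$ is free, and that some integers $n_0,\dots,n_m$ satisfy
\begin{equation}\label{eq.rel}
\sum_{a=0}^mn_a\J_{j,z_a}=0\qquad\text{for }0\le j\le2m .
\end{equation}
Then $n_0=0$.
\end{proposition}

\begin{proof}
We attach the index $a$ to the objects of Proposition~\ref{prop.lin} at the point $z_a$. At $z_0$ we use a chart in which this point is free.

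\emph{Choice of the derivations.} Let $\mathbb K_k$ be the field generated by $w_0$ and by the coefficients, at $z_0$, of $\eta$ and of the terms of degree less than $k$ of $B$. For some $k\ge1$, the remaining coefficients of $B$ are algebraically independent over $\mathbb K_k$. Indeed, $w_0$ is either transcendental over all the coefficients of $\eta$ and $B$, or algebraic over finitely many of them.

Given any $f\in x_1^{k+1}\RR[[x]]$, we can therefore choose a derivation $D$ which vanishes on $\mathbb K_k$ and satisfies $DB=e^{-2\eta}\partial_1(e^{2\eta}f)$ at $z_0$. For this derivation, $Db_0=Dw_0=0$, and at $z_0$ we have $f_1=0$ and $f_2=f$. Applying $D$ to \eqref{eq.rel} gives
\begin{equation}\label{eq.linrel}
n_0Q_{0,j}f+\sum_{a=1}^mn_a\big(P_{a,j}f_{a,1}+Q_{a,j}f_{a,2}\big)=0,\qquad0\le j\le2m,
\end{equation}
for some series $f_{a,1},f_{a,2}$, about which we know nothing.

\emph{Elimination.} Let $\mathbb E$ be the fraction field of $\RR[[b-b_0,w-w_0]]$. The ring $\mathbb E[\partial_b,\partial_w]$ is a Noetherian domain, so it has a skew field of fractions. Any $2m+1$ rows of length $2m$ over this ring are therefore linearly dependent on the left. We obtain differential operators $Y_0,\dots,Y_{2m}$, not all zero, such that
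\begin{equation}\label{eq.syz}
\sum_jY_jP_{a,j}=\sum_jY_jQ_{a,j}=0\qquad(1\le a\le m).
\end{equation}
Suppose that $n_0\ne0$. By \eqref{eq.linrel}, the differential operator $\big(\sum_jY_jQ_{0,j}\big)x_1^{k+1}$ annihilates every power series, so it is zero. Hence
\begin{equation}\label{eq.syz0}
\sum_jY_jQ_{0,j}=0 .
\end{equation}

\emph{Counting roots.} Let $d=\max_j(\operatorname{ord}Y_j+5j)$. Let $\upsilon_j$ be the part of degree $d-5j$ of the symbol of $Y_j$. The polynomial
\[\Pi(T)=\sum_{j=0}^{2m}\frac{\upsilon_j\,T^j}{j!\,(j+1)!}\]
has coefficients in the field $\mathbb E(t,s)$ and is not zero. Take principal symbols in \eqref{eq.syz} and \eqref{eq.syz0}. By \eqref{eq.symbols},
\[\Pi(\mu_0)=0,\qquad\text{and}\qquad\Pi(\mu_a)=(T\Pi)'(\mu_a)=0\quad(1\le a\le m).\]
Since $\mu_a\neq0$, each of $\mu_1,\dots,\mu_m$ is a multiple root of $\Pi$.

The element $\mu_a$ determines the square of the positive quadratic form $|t\,\dd b+s\,\dd w|^2_{g_a}$. It therefore determines the form itself, and thus the type of $z_a$. So $\mu_0,\dots,\mu_m$ are distinct, and $\Pi$ has at least $2m+1$ roots counted with multiplicity. This contradicts $\deg\Pi\le2m$.
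\end{proof}

We say that $\tilde x\in\tilde M$ is a \emph{twin} of $x\in M$ if some germ of diffeomorphism sending $\tilde x$ to $x$ matches the metrics and the fields to infinite order.

\begin{corollary}\label{cor.twin}
Assume that $B$ and $\tilde B$ are proper and that the free points are dense in $M$. Suppose that $J_j=\tilde J_j$ on $\{b<b_1\}$ for all $j$, where $b_1\le+\infty$. Then the points which have a twin are dense in $\{B<b_1\}$.
\end{corollary}

\begin{proof}
The set $\mathcal O$ of values which are regular for both $\Theta$ and $\tilde\Theta$ is open. It has full measure by Sard's theorem. By Lemma~\ref{lem.reg}, $\Theta$ is a local diffeomorphism on a dense open set. Hence $\Theta^{-1}(\mathcal O)$ is open and dense, and its free points are dense in $M$.

Let $x$ be such a point, with $B(x)<b_1$. By \eqref{eq.sheets}, the sum of the $\J_j$ over the fibre of $\Theta$ through $x$ equals the sum over the corresponding fibre of $\tilde\Theta$. Grouping the points by type, we get a relation \eqref{eq.rel} for all $j$, with $z_0=x$. If no point of the second fibre had the type of $x$, then $n_0$ would be positive, contradicting Proposition~\ref{prop.indep}. A point of that type is a twin of $x$, because the fields of both surfaces equal $b$ in the coordinates $(b,w)$.
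\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{th.closed}]
By Proposition~\ref{prop.inv} and Corollary~\ref{cor.twin}, the points which have a twin are dense in $M$. Comparing the masses of $J_0$ and $\tilde J_0$, we also see that the two surfaces have the same flux.

Let $\mathcal C$ be the set of $\tilde x\in\tilde M$ for which there are a point $x\in M$ and a linear isometry $\iota:T_{\tilde x}\tilde M\to T_xM$ such that
\[\tilde\Sigma(\tilde x)=\Sigma(x),\qquad\dd\tilde\Sigma_{\tilde x}=\dd\Sigma_x\circ\iota .\]
This set is compact and contains all twins. Let $\varpi$ be a smooth retraction of a neighbourhood of $\Sigma(M)$ onto $\Sigma(M)$. The map $F=\Sigma^{-1}\circ\varpi\circ\tilde\Sigma$ is smooth near $\mathcal C$. At each point of $\mathcal C$, its differential is an isometry and $\tilde B=B\circ F$.

The set $F(\mathcal C)$ is compact and dense, so it is $M$. By the area formula,
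\[\int_MB\,\dd V_g\le\int_M\operatorname{card}\big(\mathcal C\cap F^{-1}(x)\big)\,B\,\dd V_g=\int_{\mathcal C}\tilde B\,\dd V_{\tilde g}\le\int_{\tilde M}\tilde B\,\dd V_{\tilde g}.\]
The two ends are equal. Thus the closed set $\mathcal C$ has full measure, and $\mathcal C=\tilde M$. It follows that $F$ is a local isometry between closed connected surfaces, hence a covering. The same chain of equalities shows that it has a single sheet.
\end{proof}

\section{Proof of Theorem~\ref{th.well}}\label{sec.well}
The distributions $u_{nk}=u_{nk}[1]$ no longer have compact support, so Lemma~\ref{lem.zeta} does not apply. We use the well instead.

\subsection{The trace formula}
We have $\Lh\ge hB$ in the sense of forms \cite{Mon}. Consider a normalized eigenfunction with eigenvalue at most $Ch$. Apply the Agmon identity with the weight $\delta h^{-1/2}\min(1,\operatorname{dist}(\cdot,\{B\le C+1\}))$, for a small $\delta>0$. It shows that the mass of the eigenfunction outside $\{B\le C+2\}$ is $O(h^\infty)$, uniformly.

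Hence Proposition~\ref{prop.trace} holds with $\chi=1$, and isospectrality gives $T_n=\tilde T_n$ for all $n$. The support of $T_0$ begins at $\min B$, so the two fields have the same minimum $b_{\min}$.

\subsection{Separation of the Landau levels}
Each $u_{nk}$ is a finite sum of derivatives of push-forwards, by the proper map $B$, of smooth densities. It vanishes on $(-\infty,b_{\min})$ and is smooth away from the critical values of $B$.

Let $\nu$ be an odd prime, and consider \eqref{eq.T} near the energy $\nu b_{\min}$. The levels $\nu'>\nu$ do not contribute there. A level $\nu'<\nu$ gives a smooth contribution unless $\nu b_{\min}/\nu'$ is a critical value. The fraction $\nu/\nu'$ is in lowest terms, so each critical value of $B$ or $\tilde B$ excludes at most one prime $\nu$.

For infinitely many $\nu$, the distribution $\sum_k\nu^{-2k}(u_{nk}-\tilde u_{nk})$ is thus smooth near $b_{\min}$. Inverting a Vandermonde matrix, we see that each $u_{nk}-\tilde u_{nk}$ is smooth near $b_{\min}$. It vanishes to the left of $b_{\min}$, so it is flat there.

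Choose $b_1>b_{\min}$ such that, on each surface, the set $\{B\le b_1\}$ lies in an analytic chart $\Omega$ as in Lemma~\ref{lem.nf} and in an analytic Morse chart. The densities above can then be taken analytic on $\{B<b_1\}$. In polar Morse coordinates, we see that their push-forwards are analytic on $(b_{\min},b_1)$ and extend analytically across $b_{\min}$. Flatness therefore gives $u_{nk}=\tilde u_{nk}$ on $(-\infty,b_1)$.

The supports are bounded below, so \eqref{eq.u} can be integrated. It shows that $J_j$ and $\tilde J_j$ have the same moments in $w$ over $\{b<b_1\}$. Their supports are bounded there. Hence $J_j=\tilde J_j$ on $\{b<b_1\}$.

\subsection{Conclusion}
By Corollary~\ref{cor.twin}, some point $x$ has a twin $\tilde x$. In suitable geodesic normal coordinates at $x$ and $\tilde x$, the metrics and the fields have the same Taylor series. They are analytic, so they coincide near the origin.

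An isometry between connected open subsets of two complete, simply connected, analytic Riemannian manifolds extends to a global isometry \cite[Chapter VI, \S6]{KN}. This gives $F:\tilde M\to M$, and $\tilde B=B\circ F$ by analytic continuation.\qed

\appendix
\section{Shifts of the zeta function}\label{app.zeta}
The use of vertical limits of $\zeta$ in the next proof follows Helson \cite{Hel}.

\begin{lemma}\label{lem.zeta}
Let $F_0,\dots,F_n$ be entire functions of exponential type such that
\[\sum_{k=0}^n\zeta(z+2k)F_k(z)=0\qquad\text{for }\Re z>1 .\]
Then $F_0=\dots=F_n=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: a doubling estimate.} Let $F\not\equiv0$ be entire of exponential type, and let $R,\delta>0$. We claim that there is $C$ such that, for all large $T$,
\begin{equation}\label{eq.doubling}
\sup_{|z|\le R}|F(z+i\tau)|\le C|F(i\tau)|
\end{equation}
for all $\tau\in[T,2T]$ outside a set of measure $\delta T$.

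After dividing by a power of $z$, we may assume $F(0)\ne0$. By Jensen's formula, $F$ has $O(T)$ zeros $\rho$ with $|\rho|\le6T$. By Landau's lemma \cite[\S3.9, Lemma $\alpha$]{Tit}, $F'/F=\sum_\rho(z-\rho)^{-1}+O(1)$ for $|z|\le3T$, the sum being over these zeros. Since $|1+a|\le\exp(\Re a+|a|^2/2)$, we get, for $|z|\le R$,
\[\Big|\frac{F(z+i\tau)}{F(i\tau)}\Big|\le C\exp\Big(R\Big|\sum_\rho\frac1{i\tau-\rho}\Big|+\frac{R^2}2\sum_\rho\frac1{|i\tau-\rho|^2}\Big).\]

As a function of $\tau$, the first sum has real part a signed sum of $O(T)$ Poisson kernels. Its imaginary part is, up to sign, the Hilbert transform of the unsigned sum, where zeros on the imaginary axis count as Dirac masses. By Kolmogorov's weak-type inequality, the first sum exceeds $K$ in modulus only on a set of measure $O(T/K)$.

For the second sum, remove an interval of length $\delta'$ around each $\Im\rho$. The removed set has measure $O(\delta'T)$, and the integral of the sum over the rest is $O(T/\delta')$. Chebyshev's inequality then completes the proof of the claim.

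\emph{Step 2: vertical limits.} Suppose that some $F_k$ is not zero, and take $R=2n+3$. By Step~1, there is a set $\mathcal G\subset\RR$, which fills at least half of $[T,2T]$ for all large $T$, on which \eqref{eq.doubling} holds for every non-zero $F_k$.

Let $\mathbb T$ be the group of sequences $\chi=(\chi_p)$ of complex numbers of modulus one, indexed by the primes, and let $\zeta_\chi(z)=\prod_p(1-\chi_pp^{-z})^{-1}$. By the Kronecker--Weyl theorem, the curve $\tau\mapsto(p^{-i\tau})$ is equidistributed in $\mathbb T$. So the closure $\mathcal K$ of the image of $\mathcal G$ has Haar measure at least $1/2$.

For $\tau\in\mathcal G$, the functions $F_k(z+i\tau)/\max_l|F_l(i\tau)|$ are uniformly bounded on $|z|\le R$, and one of them has modulus $1$ at $z=0$. By Montel's theorem, for each $\chi\in\mathcal K$ there are holomorphic functions $\Psi_k$ on $|z|<R$, not all zero, such that
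\begin{equation}\label{eq.limit}
\sum_k\zeta_\chi(z+2k)\Psi_k(z)=0\qquad(\Re z>1,\ |z|<R).
\end{equation}

\emph{Step 3: random Euler products.} For the Haar measure, the $\chi_p$ are independent and centred. Almost surely, $\sum\chi_pp^{-z}$ converges for $\Re z>1/2$ and $\sum\chi_p^2p^{-2z}$ converges for $\Re z>1/4$. Then $\zeta_\chi$ extends holomorphically to $\Re z>1/2$, and, for fixed $y$ and $\sigma\downarrow1/2$,
\[\log|\zeta_\chi(\sigma+iy)|=\Re\sum_p\chi_pp^{-\sigma-iy}+O(1).\]
The variance of the last sum tends to infinity. By the central limit theorem, its upper limit along a sequence $\sigma\downarrow1/2$ is $+\infty$ with probability at least $1/2$. By the zero--one law, this holds almost surely. We can thus pick $\chi\in\mathcal K$ such that $\zeta_\chi$ is holomorphic for $\Re z>1/2$ and $\zeta_\chi(\sigma+iy)$ is unbounded as $\sigma\downarrow1/2$, for every rational $y$.

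Let $k_0$ be the least index with $\Psi_{k_0}\not\equiv0$. The identity \eqref{eq.limit} extends to $\Re z>\frac12-2k_0$, $|z|<R$, and its terms with $k>k_0$ are bounded there. Choose a rational $y\in(-1,1)$ with $\Psi_{k_0}(\frac12-2k_0+iy)\ne0$. Then $\zeta_\chi(\sigma+iy)$ stays bounded as $\sigma\downarrow1/2$, a contradiction.
\end{proof}

\section{Generic fields}\label{app.gen}
\begin{proof}[Proof of Corollary~\ref{cor.closed}]
Fix a countable dense subset of $M$ and, at each of its points, an isothermal chart with $\eta(0)=0$. At each point, the coefficients of $\eta$ generate a countable field. There are thus countably many non-zero polynomials over that field in the Taylor coefficients of $B$. Each of them vanishes on a closed nowhere dense set of fields, because a finite jet of $B$ can be varied freely, even with the flux fixed. So Assumption~\ref{ass.gen}(i) holds on a residual set.

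The linear map which sends the $9$-jet of $B$ at a point to the $1$-jet of $\Sigma$ is onto. To see this, test it on $|x|^{2k}$ and $x_i|x|^{2k}$, $0\le k\le4$, in normal coordinates; the resulting matrix is triangular and invertible. The condition $\operatorname{rank}\dd\Sigma<2$ therefore has codimension $4>\dim M$. The condition $\Sigma(x)=\Sigma(x')$, for $x\neq x'$, has codimension $5>2\dim M$. By the multijet transversality theorem \cite{GG}, $\Sigma$ is an embedding for a dense set of fields. This condition is open, and it is preserved when $B$ is multiplied by a constant, so the flux can be prescribed. Theorem~\ref{th.closed} now applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.well}]
If $u$ is small in $\mathscr H$, it is uniformly small in $\mathscr C^2$. Then $B_0+u$ is positive and has a unique global minimum, which is non-degenerate. Its critical points lie in a compact set, so by analyticity it has finitely many critical values.

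The space $\mathscr H$ contains the products of polynomials with $e^{-|x|^2}$, so it realizes all finite jets at every point. As above, all rational points are free for a residual set of $u$. Theorem~\ref{th.well} now applies.
\end{proof}

\end{document}
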